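# Hybrid Weyl bounds for GL(2) over number fields via an $L^4$ restriction estimate

Claude

*Autonomous unpublished manuscript*

**Abstract.** Yang proved that $L(1/2,\pi)\ll C_\infty(\pi)^{1/4+\varepsilon}C_{\rm fin}(\pi)^{1/6+\varepsilon}$ for cusp forms on $\mathrm{GL}_2$ over a number field with simple supercuspidal ramification at one prime. We prove the full Weyl bound $L(1/2,\pi)\ll C(\pi)^{1/6+\varepsilon}$ when the conductor is the cube of an arbitrary ideal. All local types are allowed, provided that at each place the conductor of the central character is at most the cube root of that of $\pi$. This follows from a short fourth moment estimate that contains Yang's as a special case. We also obtain unconditional Weyl bounds for Rankin–Selberg and triple product $L$-functions of cube level.

## 1. Introduction

### 1.1. Previous results

Let $F$ be a number field. Let $\pi$ be a unitary cuspidal representation of $\mathrm{GL}_2/F$ with central character $\omega$, conductor $\mathfrak n=\prod\mathfrak p_v^{n_v}$ and analytic conductor $C(\pi)=C_\infty(\pi)N\mathfrak n$. Let $\theta\le 7/64$ be an exponent towards the Ramanujan conjecture. The best previous results known to us are the following.

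* Yang [Y1] takes $\mathfrak n=\mathfrak q^3$ with $\mathfrak q$ prime, and fixes $\omega$ and a simple supercuspidal $\pi_{\mathfrak q}$. Summing over $C_v(\pi)\le C_v$ for $v\mid\infty$, he proves
$$\sum_\pi |L(\tfrac12,\pi)|^4\ll \Big(\prod_{v\mid\infty}C_v\Big)^{1+\varepsilon}N\mathfrak q^{2+\varepsilon}.\tag{1}$$
Hence $L(1/2,\pi)\ll C_\infty(\pi)^{1/4+\varepsilon}N\mathfrak n^{1/6+\varepsilon}$.
* Hu, Petrow and Young [HPY], building on [CI, PY], take $F=\mathbb Q$, $\omega=1$ and square-full conductor, with a condition at $2$. They prove $L(1/2,\pi)\ll C(\pi)^\varepsilon C_\infty(\pi)^{1/6}\prod p^{\lceil n_p/2\rceil/3}$.
* For general $\pi$, Yang [Y2] obtains the exponent $1/4-1/120$, and $1/4-(1-2\theta)/24$ for fixed $\omega$. Improving [HY], he also proves $L(1/2,\pi\times\sigma)\ll_\sigma C(\pi)^{1/2-1/60+\varepsilon}$.
* For fixed level over $\mathbb Q$, Weyl bounds in the spectral aspect are known for standard [Iv, Ju, JM1], Rankin–Selberg [JM2, LLY] and triple product [BJN, A+] $L$-functions.
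* Miao and Zhang [MZ] prove $L(1/2,f\times g\times h)\ll p^{2+2\theta+\varepsilon}$ for holomorphic forms of levels $1,1,p^3$ and large fixed weights $k,k,2k$.

### 1.2. New results

We write $|\cdot|_v$ for the normalized absolute value. The symbol $|\cdot|$ denotes the usual absolute value on $\mathbb C$, or the norm of an idele. For finite $v$, the numbers $C_v(\pi)$ and $C_v(\omega)$ are the norms of the local conductors.

For $v\mid\infty$, realize $\pi_v$ as a subquotient of $\chi_1\boxplus\chi_2$ and put $\mu_j=(\partial\chi_j/\partial y)(1)$. At complex places this is the holomorphic derivative. Set
$$C_v(\pi)=\big((1+|\mu_1|)(1+|\mu_2|)\big)^{[F_v:\mathbb R]},\qquad C_v(\omega)=(1+|\mu_1+\mu_2|)^{[F_v:\mathbb R]},\qquad \tau_v(\pi)=\frac{\mu_1\mu_2}{4\pi^2}.$$
These conductors agree with the usual ones up to bounded factors.

Fix $A\ge1$. Our families depend on the following data.

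* A unitary Hecke character $\omega$, an ideal $\mathfrak n$, and numbers $C_v\ge1$ for $v\mid\infty$. For finite $v$ put $C_v=N\mathfrak p_v^{n_v}$.
* A finite set $T$ of places and, for $v\in T$, elements $\ell_v,\tau_v\in F_v^\times$. With $Q_v=|\ell_v|_v$, we require
$$|\tau_v|_v=C_v,\qquad 1<Q_v\le C_v^{1/3},\qquad C_v(\omega)\le\begin{cases}Q_v,& v\nmid\infty,\\ AQ_v,& v\mid\infty.\end{cases}$$

Put $C=\prod_vC_v$ and $Q=\prod_{v\in T}Q_v$. At finite $v\in T$, Lemma 6 attaches to $\pi_v$ an invariant $\tau_v(\pi)\in F_v^\times/(1+\ell_v^{-1}\mathcal O_v)$ of absolute value $C_v$. Let $\mathcal F$ be the set of cuspidal $\pi$ with conductor $\mathfrak n$ and central character $\omega$ such that
$$|\tau_v(\pi)/\tau_v-1|_v\le Q_v^{-1}\quad(v\in T),\qquad C_v(\pi)\le C_v\quad(v\mid\infty,\ v\notin T).$$
Every $\pi\in\mathcal F$ has $C(\pi)\ll C$.

**Theorem 1.** (a) *We have*
$$\sum_{\pi\in\mathcal F}|L(\tfrac12,\pi)|^4\ll_{F,A,\varepsilon}\frac{C^{1+\varepsilon}}{Q}.$$
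(b) *Let $\sigma$ be a unitary cuspidal representation of $\mathrm{GL}_2/F$ with conductor prime to $\mathfrak n$. Summing over those $\pi\in\mathcal F$ for which $L(s,\pi\times\sigma)$ is entire,*
$$\sum_{\pi}|L(\tfrac12,\pi\times\sigma)|^2\ll_{F,A,\sigma,\varepsilon}\frac{C^{1+\varepsilon}}{Q}.$$

A simple supercuspidal representation has central character of conductor exponent at most $1$. So (1) follows from the case $\mathfrak n=\mathfrak q^3$, $T=\{\mathfrak q\}$ of (a).

**Corollary 2.** *Suppose that $C_v(\omega)\le C_v(\pi)^{1/3}$ for finite $v$, and $C_v(\omega)\le AC_v(\pi)^{1/3}$ for $v\mid\infty$. With $\sigma$ as above,*
$$|L(\tfrac12,\pi)|^4+|L(\tfrac12,\pi\times\sigma)|^2\ll C(\pi)^\varepsilon\, C_\infty(\pi)^{2/3}\prod_{v\nmid\infty} N\mathfrak p_v^{\lceil 2n_v/3\rceil}.$$
*In particular, if $\mathfrak n$ is a cube, or is supported on a fixed finite set of primes, then*
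$$L(\tfrac12,\pi)\ll C(\pi)^{1/6+\varepsilon},\qquad L(\tfrac12,\pi\times\sigma)\ll C(\pi)^{1/3+\varepsilon}.$$

Both are Weyl bounds in the full analytic conductor. For example, take a newform over $\mathbb Q$ of level $p^3$ and trivial character, with weight or spectral parameter of size $K$. Ignoring $\varepsilon$, [Y1] gives $p^{1/2}K^{1/2}$ and [HPY] gives $p^{2/3}K^{1/3}$. Corollary 2 gives $p^{1/2}K^{1/3}$. It also allows any integer $q$ in place of $p$, and any nebentypus modulo $q$. The Rankin–Selberg case for general $F$ and $\omega$ is left open in [Y1, §1.3].

The next theorem removes $\theta$ and the weight condition from [MZ].

**Theorem 3.** *Let $\pi,\sigma_1,\sigma_2$ be cuspidal representations of $\mathrm{PGL}_2/F$. Suppose that $\sigma_1,\sigma_2$ are unramified at all finite places, and that $\pi$ has conductor $\mathfrak q^3$ for an ideal $\mathfrak q$ prime to $2$. Then*
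$$L(\tfrac12,\pi\times\sigma_1\times\sigma_2)\ll_{F,\sigma_1,\sigma_2,\pi_\infty,\varepsilon}N\mathfrak q^{2+\varepsilon}.$$

We do not go below the exponent $1/6$. Places where $\omega$ is too ramified must be left out of $T$, and they contribute the convexity exponent.

### 1.3. Method

Following Bernstein–Reznikov [BR] and Michel–Venkatesh [MV], we bound the moment by the $L^2$-norm of a product $\phi E$ of two automorphic functions. For $\mathfrak n=\mathfrak q^3$ with $\mathfrak q$ prime, our local vectors are essentially those of [Y1].

We do not expand $\langle|\phi|^2,|E|^2\rangle$ spectrally. Instead we bound $\|\phi\|_4$ and $\|E\|_4$ by a local Fourier restriction estimate. At archimedean places this is the bilinear argument of Fefferman [Fe] and Hörmander [Hö]. At finite places we compare a trace with the dimension of an eigenspace, in the spirit of Sarnak–Xue [SX]. No result of [Y1] or [Y2] is used.

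### 1.4. Notation and standard facts

Let $G=\mathrm{GL}_2$, with centre $Z$ and upper triangular subgroup $B$. Put $[G]=Z(\mathbb A)G(F)\backslash G(\mathbb A)$, $K_v=G(\mathcal O_v)$, and
$$n(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad \bar n(x)=\begin{pmatrix}1&0\\x&1\end{pmatrix},\qquad a(y)=\begin{pmatrix}y&0\\0&1\end{pmatrix}.$$
Group elements act on functions by right translation. At a finite place we write $q=N\mathfrak p$, $U_0=\mathcal O^\times$ and $U_i=1+\mathfrak p^i$. We give $\mathcal O$ and $U_0$ volume $1$. At archimedean places, $d^\times y=dy/|y|_v$.

The value of $\varepsilon$ may change from line to line. A factor $O(1+\log Q_v)$ at each $v\in T$ costs only $Q^\varepsilon$ in total. Likewise, a bounded factor at each $v\mid\mathfrak n$ costs $C^\varepsilon$.

Let $\psi=\prod\psi_v$, where $\psi_v$ has conductor $\mathcal O_v$ for finite $v$ and $\psi_v(x)=e^{2\pi i\operatorname{tr}x}$ for $v\mid\infty$. We choose these so that $x\mapsto\psi(y_0x)$ is trivial on $F$ for some finite idele $y_0$. Put
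$$W_\varphi(y)=\int_{F\backslash\mathbb A}\varphi\big(n(b)a(y/y_0)\big)\psi(-y_0b)\,db .$$
We use the following facts; see [Ca, Ke, MV, Li, BB].

1. The map $\varphi\mapsto W_\varphi$ identifies a cuspidal $\pi$ with the tensor product of its local Kirillov models. These contain $C_c^\infty(F_v^\times)$, and $n(b)a(t)W(y)=\psi_v(by)W(ty)$.
2. The newvector has Kirillov function $\lambda_\pi(y\mathcal O_v)|y|_v^{1/2}$. It is fixed by the group $K_1(\mathfrak p^{n_v})$ of matrices in $K_v$ with bottom row $\equiv(0,1)$, and $n_v$ is minimal with this property.
3. Suppose $W_\varphi=\prod W_v$, where $W_v$ is the normalized spherical vector outside a finite set $S$. Then Rankin–Selberg theory and the bound $L(1,\mathrm{Ad}\,\pi)\ll C(\pi)^\varepsilon$ give
$$\|\varphi\|_2^2\ll O(1)^{\#S}C(\pi)^\varepsilon\prod_{v\in S}\int|W_v(y)|^2d^\times y.\tag{2}$$
4. The exponent $\theta=7/64$ is admissible at every place.

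## 2. The restriction estimate

For $v\in T$ let $\chi_v$ be a unitary character of $F_v^\times$. Assume its conductor is $\le Q_v$ if $v$ is finite, and $\ll Q_v$ if $v\mid\infty$. Put
$$\Phi_v(c,d)=\chi_v(d)\psi_v(-\ell_vc/d).$$
At finite places we set $\Phi_v(c,d)=0$ unless $d$ is a unit. We define a set $\mathcal X_v$ of row vectors, a grid $X_v$, and a probability space $\Omega_v$ of matrices.

* Let $v$ be finite, with $Q_v=q^m$. Then $\mathcal X_v$ is the set of primitive vectors in $\mathcal O_v^2$, the grid $X_v\subset\mathcal X_v$ is a set of representatives for $\mathbb P^1(\mathcal O/\mathfrak p^m)$, and $\Omega_v=K_v$.
* Let $v\mid\infty$. Then $\mathcal X_v=\{(1,x):|x-1|\le1/3\}$. The grid $X_v$ consists of the $(1,x)$ with $|x-1|\le1/2$ and $10|\ell_v|x\in\mathbb Z$, or $\mathbb Z[i]$ if $v$ is complex. Finally, with normalized Lebesgue measure,
$$\Omega_v=\left\{\begin{pmatrix}t&-z\\0&1\end{pmatrix}:|t-1|\le\tfrac1{10},\ |z|\le\tfrac1{10}\right\}.$$

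Write $\xi\wedge\eta$ for the determinant of two row vectors.

**Lemma 4.** *For $\xi,\eta\in X_v$ and $k\in\Omega_v$ there is a decomposition*
$$\Phi_v(\xi k)\overline{\Phi_v(\eta k)}=\mathcal A_v(\xi,\eta;k)+\mathcal B_v(\xi,\eta;k)$$
*with the following properties, uniformly in $v$.*

(a) *For each $k$, the matrix $\mathcal A_v(\cdot,\cdot\,;k)$ has operator norm $O(1)$.*

(b) *The kernel $\mathcal B_v$ vanishes for $\xi=\eta$, and for all coefficients $w$,*
$$\int_{\Omega_v}\Big|\sum_{\xi,\eta}w(\xi,\eta)\mathcal B_v(\xi,\eta;k)\Big|^2dk\ll\sum_{\xi\ne\eta}\frac{|w(\xi,\eta)|^2}{|\xi\wedge\eta|_v}.$$

*Proof for $v\mid\infty$.* Let $\mathcal A_v$ be the diagonal part, so that (a) is clear. For $|y-1|<1$ we have $\chi_v(y)=\psi_v(\ell'\log y)$ with $|\ell'|\ll|\ell|$.

Majorize $\Omega_v$ by a smooth weight supported in $|t-1|,|z|\le1/5$, and expand the square in (b). Two pairs of grid points $(x_1,x_2)$ and $(x_3,x_4)$ contribute a smooth integral $I$ of $\psi_v(\Theta)$, where
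$$\Theta(t,z)=\ell'\sum_i\epsilon_i\log(x_i-z)-\ell t\,p_1,\qquad p_j=\sum_i\frac{\epsilon_i}{(x_i-z)^{j}},\qquad(\epsilon_i)=(1,-1,-1,1).$$
Put $\Delta=|x_1+x_4-x_2-x_3|+|x_1x_4-x_2x_3|$.

Let $P=(x-z)^{-1}$ and $P'=(x'-z)^{-1}$, both of size $\asymp1$. Each sum $P^j+P'^j$ is a Lipschitz function of $(x+x',xx')$. Conversely, $(x+x',xx')$ is a Lipschitz function of $(P+P',P^2+P'^2)$, because
$$(x-z)(x'-z)=\frac1{PP'},\qquad x+x'-2z=\frac{P+P'}{PP'}.$$
Hence $|p_j|\ll_j\Delta\ll|p_1|+|p_2|$. Now
$$\partial_t\Theta=-\ell p_1,\qquad\partial_z\Theta=-\ell'p_1-\ell tp_2,\qquad\partial_zp_j=jp_{j+1}.$$
So $|\nabla\Theta|\gg|\ell|\Delta$, and every derivative of $\Theta$ of positive order is $O(|\ell|\Delta)$. At a complex place $\Theta$ is holomorphic, so the same holds for the real phase $\Theta+\bar\Theta$. Integration by parts gives $I\ll(1+|\ell|\Delta)^{-6}$.

The identity
$$(x_1-x_2)(x_1-x_3)=x_1(x_1+x_4-x_2-x_3)-(x_1x_4-x_2x_3)$$
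now yields
$$I\ll\big(1+|\ell||x_1+x_4-x_2-x_3|\big)^{-3}\big(1+|\ell||x_1-x_2||x_1-x_3|\big)^{-3}.$$
Summing over $x_4$ and then $x_3$ gives $O(|x_1-x_2|_v^{-1})$. Part (b) follows from $2|ww'|\le|w|^2+|w'|^2$ and symmetry.

*Proof for finite $v$.* For a character $\nu$ of $U_0/U_m$, with conductor exponent $c(\nu)$, put
$$\mathcal K_\nu(\xi,\eta;k)=\int_{U_0}\Phi_v(\xi ka(t))\overline{\Phi_v(\eta ka(t))}\,\bar\nu(t)\,d^\times t .$$
The kernel to be decomposed is $\sum_\nu\mathcal K_\nu$. The vectors $(\Phi_v(\xi ka(t)))_{\xi}$, for $t\in U_0/U_m$, are orthogonal and have squared norm $q^m$. So each matrix $\mathcal K_\nu(\cdot,\cdot\,;k)$ has norm $q^m/[U_0:U_m]\le2$.

Let $e=\operatorname{ord}_v2$. Call $\nu$ *regular* if $c(\nu^2)\ge\max(1,c(\nu)-e)$. Squaring maps $U_i$ onto $U_{i+e}$ for $i>e$. Hence an irregular $\nu$ has $c(\nu)\le2e+1$, and has $\nu^2=1$ if $e=0$. There are thus $O_F(1)$ irregular characters. Let $\mathcal A_v$ be the sum of the corresponding $\mathcal K_\nu$. This proves (a).

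For $1\le r\le m$, let $\mathcal B^r$ be the sum of the $\mathcal K_\nu$ with $\nu$ regular and $c(\nu)=r$. Write $\xi k=(c,d)$ and $\eta k=(c',d')$. Then $\mathcal K_\nu$ vanishes unless $d,d'$ are units, in which case
$$\mathcal K_\nu(\xi,\eta;k)=\chi_v(d/d')\int_{U_0}\psi_v\Big(-\frac{\ell t\,(\xi\wedge\eta)\det k}{dd'}\Big)\bar\nu(t)\,d^\times t .$$
This Gauss sum is at most $2q^{-r/2}$ in absolute value. It vanishes unless $|\xi\wedge\eta|_v=q^{r-m}$, and there are at most $2q^{m+r}$ such pairs.

For such a pair, $\eta$ is a unit multiple of $\xi$ modulo $\mathfrak p^{m-r}$. Since $\chi_v$ is trivial on $U_m$, the function $\mathcal K_\nu(\xi,\eta;\cdot)$ factors through $\Gamma=G(\mathcal O/\mathfrak p^r)$. It lies in
$$I_\nu=\{f\in L^2(\Gamma):f(kb)=\nu(b_{11}/b_{22})f(k)\text{ for lower triangular }b\}.$$
These spaces are mutually orthogonal in $L^2(K_v)$, and $\Gamma$ acts on them by left translation. Let $\varrho$ be an irreducible constituent of $I_\nu$, with $\nu$ regular of conductor exponent $r$.

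*Claim 1: $\dim\varrho\ge q^{r-e}/2$.* Put $i=c(\nu^2)$, and choose $t=1+x\in U_{i-1}$ with $\nu^2(t)\neq1$. By Frobenius reciprocity, $\operatorname{diag}(t^{-1},t)$ acts nontrivially on $\varrho$. The identity
$$\bar n(1)n(x)\bar n(-1)=n(x/t)\operatorname{diag}(t^{-1},t)\,\bar n(-x/t)$$
shows that this element lies in the normal closure of $n(\mathfrak p^{i-1})$. So $\varrho$ contains a character of $n(\mathcal O)$ that is nontrivial on $n(\mathfrak p^{i-1})$. The orbit of that character under $a(U_0)$ has at least $q^i/2$ elements, which proves the claim.

*Claim 2: $\varrho$ occurs in $I_{\nu'}$ for at most $2q^e$ characters $\nu'$.* Conjugate the lower triangular subgroup to $B$. The double cosets of $B$ in $\Gamma$ are represented by $\bar n(\varpi^i)$ for $0\le i\le r$, where $\varpi$ is a uniformizer. With $c=\varpi^i$,
$$\bar n(c)\begin{pmatrix}t&x\\0&1\end{pmatrix}\bar n(-c)=\begin{pmatrix}t-cx&x\\c(t-cx-1)&1+cx\end{pmatrix}.$$
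Apply Mackey's criterion, first with $t=1+cx$, and then with $x=0$ and $t\in U_{r-i}$. It shows that, for some $i$, we have $\nu\nu'=1$ on $U_i$ and $\nu=\nu'$ on $U_{r-i}$. Then $\nu^2$ is trivial on $U_{\max(i,r-i)}$, so regularity gives $\min(i,r-i)\le e$. Thus $\nu'=\nu^{\pm1}$ on $U_e$, which proves the claim.

Consider the positive operator
$$\mathcal Gf=\sum_{\xi,\eta}\big\langle f,\mathcal B^r(\xi,\eta;\cdot)\big\rangle\,\mathcal B^r(\xi,\eta;\cdot)$$
on $L^2(\Gamma)$. Left translation permutes the functions $\mathcal B^r(\xi,\eta;\cdot)$ up to scalars of modulus one, so it commutes with $\mathcal G$. If $\mathcal G\ne0$, its top eigenspace therefore contains some $\varrho$ as above. Let $P_\varrho$ be the isotypic projection. By Claim 2,
$$\|\mathcal G\|\dim\varrho\le\operatorname{tr}(\mathcal GP_\varrho)=\sum_{\xi,\eta}\|P_\varrho\mathcal B^r(\xi,\eta;\cdot)\|^2\le2q^{m+r}\cdot2q^e\cdot4q^{-r}.$$
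By Claim 1, $\|\mathcal G\|\le32q^{2e}q^{m-r}$. This is (b) for $\mathcal B^r$. Different values of $r$ contribute orthogonal functions, so (b) follows. ∎

Let $\mathcal X,X,\Omega,\Phi$ denote the products over $v\in T$. For $M\ge1$, call a finite family $(\xi_i)$ *$M$-spaced* if, for every $i$ and all $\delta_v\ge1/Q_v$,
$$\#\{j\ne i:|\xi_i\wedge\xi_j|_v\le\delta_v\text{ for all }v\in T\}\ll Q^\varepsilon M\prod_{v\in T}\delta_v .$$
Such a family has $O(Q^\varepsilon M)$ members. The grid $X$ is $Q$-spaced. Put $N_0=2[F:\mathbb Q]$.

**Proposition 5.** *Let $(\xi_i)$ be an $M$-spaced family in $\mathcal X$. Let $c_i$ be functions of the archimedean part $k_\infty$ of $k$, whose derivatives of order $\le N_0$ are bounded by $1$. Then*
$$\Big\|\sum_ic_i(k_\infty)\Phi(\xi_ik)\Big\|_{L^4(\Omega)}^2\ll Q^\varepsilon M\Big(1+\frac MQ\Big).$$

*Proof.* Move each $\xi_i$ to a nearest point of $X$. This preserves the spacing condition. It multiplies $\Phi(\xi_ik)$ by a function of $k_\infty$ with bounded derivatives, which we absorb into $c_i$. Sobolev's inequality gives
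$$\sup_{k'_\infty}\Big|\sum_ic_i(k'_\infty)\Phi(\xi_ik)\Big|^4\ll\sum_{|\mathbf j|\le N_0}\int\Big|\sum_i\partial^{\mathbf j}c_i(k'_\infty)\Phi(\xi_ik)\Big|^4dk'_\infty,$$
so we may assume that the $c_i$ are constants.

Split the family into $O(Q^\varepsilon(1+M/Q))$ subsets $\Xi\subset X$ without repetitions. Each is $M'$-spaced, where $M'=\min(M,Q)$. It suffices to prove $\|\mathcal E\|_4^4\ll Q^\varepsilon M'^2$ for $\mathcal E(k)=\sum_{\xi\in\Xi}c_\xi\Phi(\xi k)$ with $|c_\xi|\le1$.

By Lemma 4, $|\mathcal E|^2=\sum_{J\subset T}\mathcal E_J$, where
$$\mathcal E_J=\sum_{\xi,\eta\in\Xi}c_\xi\bar c_\eta\prod_{v\in J}\mathcal B_v\prod_{v\in T\setminus J}\mathcal A_v.$$
Fix $k_v$ for $v\notin J$, and sum first over the coordinates outside $J$. By Lemma 4(a), this produces coefficients $w$ with
$$|w(\xi_J,\eta_J)|^2\ll Q^\varepsilon\, \mathsf n(\xi_J)\,\mathsf n(\eta_J),$$
where $\mathsf n(\xi_J)$ is the number of points of $\Xi$ above $\xi_J$. The tensor product of the bounds in Lemma 4(b) then gives
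$$\|\mathcal E_J\|_2^2\ll Q^\varepsilon\sum_{\substack{\xi,\eta\in\Xi\\ \xi_v\ne\eta_v\ (v\in J)}}\ \prod_{v\in J}|\xi\wedge\eta|_v^{-1}.$$
For $J=\emptyset$ the sum is $(\#\Xi)^2$. Otherwise $\xi\neq\eta$, and we split each $|\xi\wedge\eta|_v$, $v\in J$, into $O(1+\log Q_v)$ dyadic ranges. By the spacing condition, each choice of ranges contributes $O(Q^\varepsilon M'^2)$. ∎

## 3. Local vectors

We show that a Kirillov function concentrated near $1$ is an eigenvector, exactly or approximately, for small lower unipotent matrices. We use the identity
$$n(-b)\bar n(x)n(b)=\begin{pmatrix}1-bx&-b^2x\\x&1+bx\end{pmatrix}.\tag{3}$$

**Lemma 6.** *Let $v$ be finite. Suppose $n=n_v\ge3m\ge3$ and $\omega_v$ is trivial on $U_m$. Then $L(s,\pi_v)=1$. Moreover, there is $\tau_v(\pi)\in F_v^\times$ of valuation $-n$, unique modulo $U_m$, such that the Kirillov function $W=1_{U_m}$ satisfies*
$$\bar n(x)W=\psi_v(\tau_v(\pi)x)\,W\qquad(x\in\mathfrak p^{n-m}).$$

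*Proof.* If $L(s,\pi_v)\ne1$, then either $n\le1$ or $n$ equals the conductor exponent of $\omega_v$. Both are excluded. So the newvector is $W_0=1_{U_0}$, and $W$ is the average of $\psi_v(-b)n(b)W_0$ over $b\in\mathfrak p^{-m}$. By (3), $W$ is fixed by $\bar n(\mathfrak p^n)$.

Up to scalars, $W$ is the only vector that is fixed by $a(U_m)$ and transforms by $\psi_v$ under $n(\mathfrak p^{-m})$. We check that $\bar n(x)W$ has both properties for $x\in\mathfrak p^{n-m}$.

For $t\in U_m$ we have $a(t)\bar n(x)=\bar n(x/t)a(t)$ and $x/t\equiv x\pmod{\mathfrak p^n}$. This gives the first property. For $b\in\mathfrak p^{-m}$, the element $t=1+bx$ lies in $U_m$ because $n\ge3m$. Hence
$$n(b)\bar n(x)W=\bar n(x/t)\operatorname{diag}(t,t^{-1})\,n(b/t)W=\psi_v(b)\,\bar n(x)W.$$
So $\bar n(x)W=\psi_v(\tau x)W$ for a unique $\tau\in\mathfrak p^{-n}/\mathfrak p^{m-n}$.

Suppose $\tau\in\mathfrak p^{1-n}$. Then $\bar n(\mathfrak p^{n-1})$ fixes $W$, and hence also $W_0=\sum_{t\in U_0/U_m}a(t)W$. The upper triangular elements of $K_1(\mathfrak p^{n-1})$ fix $W_0$ as well. By the Iwahori decomposition, all of $K_1(\mathfrak p^{n-1})$ fixes $W_0$. This contradicts the minimality of $n$. ∎

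For $v\in T$ put $\rho_v=\tau_v/\ell_v$. For archimedean $v\notin T$, put $\ell_v=Q_v=1$ and choose $\rho_v=\tau_v$ with $|\rho_v|_v=C_v$. Then, for all $v\mid\infty$ and $\pi\in\mathcal F$,
$$|\ell_v|^2+|\ell_v||\mu_1+\mu_2|+|\tau_v(\pi)-\tau_v|\ll|\rho_v|.\tag{4}$$
Let $\mathsf E,\mathsf F,\mathsf H$ be the standard $\mathfrak{sl}_2$-triple at $v$, with $\mathsf F=\partial_x\bar n(x)|_{x=0}$. At a complex place there is also the conjugate triple.

**Lemma 7.** *Let $v\mid\infty$ and $\pi\in\mathcal F$. Consider Kirillov functions $Q_v^{1/2}\eta(\ell_v(y-1))$, with $\eta$ smooth and supported in $|x|\le1/2$. The operator $\rho_v^{-1}(\mathsf F-2\pi i\tau_v)$ acts on $\eta$ as a second order differential operator whose coefficients, and all their derivatives, are $O(1)$. At a complex place, the same holds for $\bar\rho_v^{-1}(\bar{\mathsf F}-2\pi i\bar\tau_v)$.*

*Proof.* Put $\vartheta=y\partial_y-1/2$. In the Kirillov model, $\mathsf E=2\pi iy$ and $\mathsf H-1=2\vartheta-\mu_1-\mu_2$. The Casimir relation $4\mathsf E\mathsf F+(\mathsf H-1)^2=(\mu_1-\mu_2)^2$ gives
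$$\mathsf F-2\pi i\tau_v=-\frac{\vartheta^2-(\mu_1+\mu_2)\vartheta}{2\pi iy}+2\pi i\Big(\frac{\tau_v(\pi)}y-\tau_v\Big).$$
Substitute $y=1+x/\ell_v$ and apply (4). For the conjugate triple, unitarity shows that the parameters are $-\bar\mu_1,-\bar\mu_2$, and the same computation applies. ∎

## 4. Two $L^4$ bounds

Fix a unitary Hecke character $\omega_0$ and an ideal $\mathfrak n_0$ prime to $\mathfrak n$. They are trivial for Theorem 1(a). For Theorem 1(b) they are the central character and conductor of $\tilde\sigma$.

Let $S$ consist of the archimedean places and the divisors of $\mathfrak n\mathfrak n_0$. For finite $v\in S\setminus T$, put $\ell_v=1$ and let $\rho_v^{-1}$ generate $\mathfrak n\mathfrak n_0\mathcal O_v$. We regard $\ell$ and $\rho$ as ideles with component $1$ outside $S$. Then
$$R:=\prod_{v\in S}|\rho_v|_v\asymp C/Q.$$

A *test function* is a smooth function $h$ on $G(F)\backslash G(\mathbb A)$ that has central character $\omega_0$, is fixed by $K_1(\mathfrak n_0)$, and is bounded together with each archimedean derivative. Let $\mathcal S(h)$ be the sum of the sup norms of its derivatives up to a sufficiently large order, depending only on $F$.

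Let $\alpha=\prod_{v\in T}\alpha_v$. Here $\alpha_v=1_{\mathcal O_v}$ for finite $v$, and $\alpha_v$ is a fixed smooth function supported in $|b-1|\le1/10$ for $v\mid\infty$. Define
$$\mathcal T_\alpha h=Q^{1/2}\int_{F_T}\alpha(b)\psi(-\ell b)\,n(\ell b)h\,db,\qquad F_T=\prod_{v\in T}F_v.$$
Let $\mathbb E_t$ denote the average over those $t\in F_T^\times$ with $a(t)\in\Omega$.

**Lemma 8.** *For a test function $h$ and $\phi=\mathcal T_\alpha h$,*
$$\|\phi\|_{L^4([G])}\ll Q^\varepsilon\mathcal S(h),\qquad\sup_g\,\mathbb E_t|\phi(ga(t)^{-1})|^2\ll Q^\varepsilon\mathcal S(h)^2.$$

*Proof.* Fix $g$. For $k\in\Omega$, let $k^*$ be its inverse transpose. Then
$$\phi(gk^*a(\ell)^{-1})=Q^{1/2}\int\alpha(b)\psi(-\ell b)\,h\big(gk^*n(b)a(\ell)^{-1}\big)\,db.\tag{5}$$
We change variables from $b$ to the projective point $\xi$ with $\xi k\propto(b,1)$. Thus the transpose of $\xi$ is proportional to the second column of $k^*n(b)$.

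At a finite $v\in T$, the function $h$ is $K_v$-invariant. So the value of $h$ in (5) depends on $k_v$ and $b_v$ only through the class of $\xi_v$ in $\mathbb P^1(\mathcal O/\mathfrak p^m)$. The integral over $b_v$ becomes $Q_v^{-1}$ times a sum over $X_v$.

At an archimedean $v\in T$, we have $\xi=(1,x)$ and $b=t/(x-z)$, with $|x-1|\le1/3$ on the support. Also $k^*n(b)=n(1/x)p$, where $p$ is lower triangular and depends smoothly on $(t,z,x)$. Conjugation by $a(\ell_v)$ divides the lower left entry of $p$ by $\ell_v$. So $a(\ell_v)pa(\ell_v)^{-1}$ stays in a fixed compact set and has bounded derivatives. Hence the value of $h$ in (5) has derivatives $O(\mathcal S(h))$ in $(t,z)$. Write the integral over $x$ as $Q_v^{-1}$ times an average of sums over translates of $|\ell_v|^{-1}\mathbb Z$ or $|\ell_v|^{-1}\mathbb Z[i]$.

Altogether, (5) is an average of sums
$$Q^{-1/2}\sum_\xi c_\xi(k_\infty)\Phi(\xi k).$$
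Here every $\chi_v$ is trivial, $\xi$ runs over a $Q$-spaced product set, and the $c_\xi$ have derivatives $O(\mathcal S(h))$. Apply Proposition 5 with $M=Q$, and integrate the fourth power over $g\in[G]$. This proves the first bound.

For the second, take $k=a(t)$. Each $\Phi_v(\xi a(t))$ is then $0$ or $\psi_v(-\ell_vtb_\xi)$. The $b_\xi$ are distinct modulo $\mathfrak p^m$ at a finite place, and are $\gg|\ell_v|^{-1}$ apart at an archimedean place. By orthogonality or the large sieve inequality, respectively, the map $(c_\xi)\mapsto\sum c_\xi\Phi_v(\xi a(t))$ has norm $O(1)$ from $\ell^2$ to $L^2$. Take the tensor product of these maps, after removing the dependence of $c_\xi$ on $t$ by Sobolev's inequality. ∎

Put $\chi=\bar\omega\omega_0$. Let $M>0$, and let $V$ be smooth and supported in $[1/2,2]$. For $x\in F_S$ let
$$\beta(x)=\beta_\infty(x_\infty)\prod_{v\in S,\ v\nmid\infty}1_{\mathcal O_v}(x_v),$$
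where $\beta_\infty$ is a fixed $C^{N_0}$ function supported where all $|x_v|\le1/10$. For $z\in Z(\mathbb A)$, $x\in F_S$ and $k\in\prod_{v\notin S}K_v$, define
$$f\big(z\,n(b)a(y)\bar n(x)k\big)=\chi(z)\,|y|^{1/2}V(M|y|)\,\beta(x)\psi(-\ell x).$$
Extend $f$ by zero to $G(\mathbb A)$, and put $E(g)=\sum_{\gamma\in B(F)\backslash G(F)}f(\gamma g)$.

Let $H(g)=|\det g|\prod_v\|(0,1)g\|_v^{-2}$, where $\|(c,d)\|_v=\max(|c|_v,|d|_v)$. On the support of $f$ we have $H=|y|$.

**Lemma 9.** (a) *For each $g$, there are $O(1+M)$ cosets $\gamma$ with $H(\gamma g)\asymp1/M$. Also $H(g)H(\gamma g)\ll1$ for $\gamma\notin B(F)$.*

(b) *If $M\ge1$, then $\|E\|_{L^4([G])}^2\ll Q^\varepsilon(1+M/Q)\|V\|_{C^{N_0}}^2$.*

*Proof.* Let $r,r'$ be the bottom rows of $\gamma g$ and $\gamma'g$, for distinct cosets $\gamma,\gamma'$. The product formula gives
$$\prod_v\frac{|r\wedge r'|_v}{\|r\|_v\|r'\|_v}=\big(H(\gamma g)H(\gamma'g)\big)^{1/2}.\tag{6}$$
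The factors on the left measure distance in $\mathbb P^1(F_v)$. They are at most $1$ at finite places and $O(1)$ at archimedean places. This proves the second assertion of (a).

Consider the points $r$ with $H(\gamma g)\asymp1/M$. Take a product of balls, at the places of $T$ and the archimedean places, whose radii have product $\delta$. By (6), it contains at most one of these points when $M\delta$ is smaller than a suitable constant. By subdividing one archimedean ball, we see that it always contains $O(1+M\delta)$ of them. This proves (a). These two facts also show that, if one of the points is the centre, the number of other points is $O(M\delta)$.

For (b), let $n_1$ equal $\bar n(-1)$ at the archimedean places of $T$ and $1$ elsewhere. Suppose $f(\gamma gkn_1)\ne0$ for some $k\in\Omega$. Then $H(\gamma g)\asymp1/M$, and at the places of $T$ the row $r$ is proportional to some $\xi_\gamma\in\mathcal X$. Indeed, at archimedean $v\in T$ the argument of $\beta$ is $t/(x-z)-1$, which forces $|x-1|\le1/3$.

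By the preceding paragraph, the $\xi_\gamma$ are $M$-spaced. By the definition of $f$,
$$f(\gamma gkn_1)=M^{-1/2}c_\gamma(k_\infty)\Phi(\xi_\gamma k),\qquad\|c_\gamma\|_{C^{N_0}}\ll\|V\|_{C^{N_0}}.$$
The hypotheses on $\omega$ ensure that the $\chi_v$ satisfy the conditions of §2. Apply Proposition 5 and integrate over $g$. ∎

## 5. A mean value estimate

Fix $\kappa=\prod_{v\mid\infty}\kappa_v\in C_c^\infty(F_\infty^\times)$, equal to $1$ near $1$. For an idele $y$, let $\mathfrak m_y$ be its fractional ideal. We say that a test function $h$ *has coefficients* $\lambda_h$ if $\lambda_h$ is supported on integral ideals and
$$W_h(y)=\kappa(y_\infty)\,\lambda_h(\mathfrak m_y)\,N\mathfrak m_y^{-1/2}.$$

**Proposition 10.** *There is a smooth function $V_0$ supported in $[1/4,4]$, depending only on $F$ and $\ell$, with $\sum_{X\in2^{\mathbb Z}}V_0(r/X)=1$ for $r>0$, such that the following holds. For every test function $h$ with coefficients $\lambda_h$, every $X>0$, and $0\le\operatorname{Re}s\le2$,*
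$$\sum_{\pi\in\mathcal F}\Big|\sum_{\mathfrak m}\frac{\lambda_\pi(\mathfrak m)\overline{\lambda_h(\mathfrak m)}}{N\mathfrak m^{1/2+s}}V_0\Big(\frac{N\mathfrak m}X\Big)\Big|^2\ll C^\varepsilon(1+|s|)^{O(1)}X^{-2\operatorname{Re}s}\,\frac{C+X}{Q}\,\mathcal S(h)^2.$$

*Proof.* **Step 1: the inner sum is a period.** Fix a smooth $V_1$ supported in $[1/2,2]$ with $\sum_{X\in2^{\mathbb Z}}V_1(Xr)=1$. Put $V(r)=r^sV_1(r)$ and
$$P(\Theta)=\int_{F^\times\backslash\mathbb A^\times}\int_{F\backslash\mathbb A}\Theta(n(b)a(y))\,V(X|y_0y|)\,|y|^{-1/2}\,db\,d^\times y.$$
Choose each $\alpha_v$ with integral $1$, and put $\phi=\mathcal T_\alpha h$. With $\hat\alpha(x)=\int\alpha(b)\psi(bx)\,db$, we have
$$W_\phi(y)=Q^{1/2}\hat\alpha(\ell(y_T-1))\,W_h(y).$$

For $v\mid\infty$, fix a smooth $\eta_v\ge0$ of integral $1$, supported in a sufficiently small neighbourhood of $0$. For $\pi\in\mathcal F$, define $\varphi\in\pi$ by $W_\varphi=\prod W_v$ as follows. At finite $v\notin T$, take the newvector. At finite $v\in T$, take $W_v=Q_v^{1/2}1_{U_m}$. At $v\mid\infty$, take
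$$W_v(y)=Q_v^{1/2}\,\eta_v(\ell_v(y-1))\,|y|_v^{3/2-s}\Big/\,\overline{\hat\alpha_v(\ell_v(y-1))},$$
omitting the denominator if $v\notin T$.

Since $\varphi$ is cuspidal, Parseval's identity and unfolding give
$$P(\varphi\bar\phi)=|y_0|^{1/2}\int_{\mathbb A^\times}W_\varphi(y)\overline{W_\phi(y)}\,V(X|y|)\,|y|^{-1/2}d^\times y=c\,X^s\sum_{\mathfrak m}\frac{\lambda_\pi(\mathfrak m)\overline{\lambda_h(\mathfrak m)}}{N\mathfrak m^{1/2+s}}V_0\Big(\frac{N\mathfrak m}X\Big).$$
Here $c\gg1$ and
$$V_0(r)=\int_{F_\infty}V_1(|y|/r)\prod_{v\mid\infty}Q_v\,\eta_v(\ell_v(y_v-1))\,dy.$$
We used that $\lambda_\pi(\mathfrak m)=0$ when a prime of $T$ divides $\mathfrak m$, by Lemma 6. The function $V_0$ has the stated properties. It remains to bound $\sum_\pi|P(\varphi\bar\phi)|^2$.

**Step 2: thickening the period.** For $x\in F_S$ put
$$\mathsf u(x)=\psi(-\ell x)\,P\big(\bar n(x/\rho)(\varphi\bar\phi)\big).$$
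This is invariant under $\mathcal O_v$ for each finite $v\in S$. For $v\notin T$ that is clear. For $v\in T$, Lemma 6 shows that $\bar n(x/\rho_v)$ multiplies $\varphi$ by $\psi_v(\ell_vx)$, and (3) shows that it fixes $\phi$.

Apply Taylor's formula with integral remainder, in each real coordinate of $F_\infty$, to the product of $\mathsf u$ and a cutoff equal to $1$ near $0$. Taking the order large enough gives an exact identity
$$\mathsf u(0)=\sum_{\mathbf j}\int_{F_S}\beta_{\mathbf j}(x)\,\partial^{\mathbf j}\mathsf u(x)\,dx.$$
There are $O(1)$ terms, and the $\beta_{\mathbf j}$ are fixed functions of the type allowed in §4.

By Leibniz's rule, each derivative acts in one of two ways. Either it applies an operator from Lemma 7 to $\varphi$, or it applies $\rho_v^{-1}\mathsf F$ or its conjugate to $\phi$. For $v\in T$, the relation $\mathsf F\,n(b)=n(b)(\mathsf F-b\mathsf H-b^2\mathsf E)$ gives
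$$\mathsf F\,\mathcal T_\alpha h=\mathcal T_\alpha\mathsf Fh-\ell_v\mathcal T_{b_v\alpha}\mathsf Hh-\ell_v^2\,\mathcal T_{b_v^2\alpha}\mathsf Eh,$$
and $|\ell_v|^2\le|\rho_v|$. For $v\notin T$, the operator $\mathsf F$ commutes with $\mathcal T_\alpha$. So $P(\varphi\bar\phi)$ is a linear combination of $O(1)$ terms
$$\int_{F_S}\beta(x)\psi(-\ell x)\,P\big(\bar n(x/\rho)(\varphi'\overline{\phi'})\big)\,dx,\tag{7}$$
with bounded coefficients that do not depend on $\pi$. Here $\phi'=\mathcal T_{\alpha'}h'$ for a derivative $h'$ of $h$, so $\phi'$ does not depend on $\pi$ either. The vector $\varphi'$ lies in $\pi$. By Lemma 7 and (2), it satisfies $\|\varphi'\|_2\ll C^\varepsilon(1+|s|)^{O(1)}$.

Use $\bar n(x/\rho)=a(\rho)\bar n(x)a(\rho)^{-1}$ and substitute $y\mapsto y/\rho$. In the coordinates that define $f$, Haar measure is $|y|^{-1}db\,d^\times y\,dx\,dk$, up to a bounded factor at each place of $S$. Thus (7) equals
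$$c'R^{1/2}\int_{[G]}(\varphi'\overline{\phi'})(ga(\rho)^{-1})\,E(g)\,dg,$$
where $c'\ll C^\varepsilon$ and $E$ is formed with $M=X|y_0|/R$.

**Step 3: Bessel's inequality.** The vectors $\varphi'$ belonging to distinct $\pi$ are orthogonal. Since $R(1+M/Q)\ll(C+X)/Q$, it suffices to show that
$$\int_{[G]}|\phi'(ga(\rho)^{-1})E(g)|^2dg\ll Q^\varepsilon\Big(1+\frac MQ\Big)\|V\|^2_{C^{N_0}}\mathcal S(h)^2.\tag{8}$$
For $M\ge1$, this follows from Cauchy–Schwarz, Lemma 8 and Lemma 9(b).

For $M<1$, Lemma 9(a) gives $|E(g)|^2\ll\sum_\gamma|f(\gamma g)|^2$. Unfold, replace $g$ by $ga(t)^{-1}$, and average over $t$. This changes $H(g)$ by a bounded factor. So the left side of (8) is
$$\ll\frac{\|V\|_\infty^2}M\int_{H(g)\asymp1/M}\mathbb E_t\big|\phi'(ga(\rho)^{-1}a(t)^{-1})\big|^2dg,$$
where $g$ runs over $Z(\mathbb A)B(F)\backslash G(\mathbb A)$. The region of integration has volume $O(M)$, and the second bound of Lemma 8 gives (8). ∎

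## 6. Proof of Theorem 1 and Corollary 2

### 6.1. The Rankin–Selberg moment

Let $h\in\tilde\sigma$ be the newvector at finite places, with Kirillov function $\kappa$ at infinity. It is a fixed test function with $\overline{\lambda_h}=\lambda_\sigma$. Since the conductors are coprime,
$$L(\tfrac12+s,\pi\times\sigma)=L^S(1+2s,\omega\omega_\sigma)\sum_{\mathfrak m}\frac{\lambda_\pi(\mathfrak m)\lambda_\sigma(\mathfrak m)}{N\mathfrak m^{1/2+s}}.\tag{9}$$
Let $\gamma_\pi(s)$ be the conductor and gamma factor of this $L$-function at $1/2+s$, normalized by $\gamma_\pi(0)=1$. Stirling's formula gives $\gamma_\pi(s)\ll C^{\operatorname{Re}s}e^{O(|s|)}$ for $0\le\operatorname{Re}s\le2$. The functional equation gives
$$|L(\tfrac12,\pi\times\sigma)|\ll\Big|\int_{(2)}\gamma_\pi(s)L(\tfrac12+s,\pi\times\sigma)\,e^{s^2}\frac{ds}s\Big|.$$

Insert (9) and the dyadic partition $V_0$, in which only $X\ge1/4$ occurs. For $X\le C$, move the contour to $\operatorname{Re}s=\varepsilon$. The factor $L^S(1+2s,\omega\omega_\sigma)$ is $O_\varepsilon(1)$ on both lines. By Minkowski's inequality and Proposition 10, the $\ell^2$-norm over $\pi$ is
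$$\ll C^\varepsilon\sum_X\min\Big\{\Big(\frac CX\Big)^{\varepsilon},\Big(\frac CX\Big)^2\Big\}\Big(\frac{C+X}Q\Big)^{1/2}\ll C^{2\varepsilon}\Big(\frac CQ\Big)^{1/2}.\tag{10}$$
This proves Theorem 1(b).

### 6.2. The fourth moment

Here we would like $h$ to be an Eisenstein series, but these are unbounded. We use instead a wave packet of Eisenstein series whose weight vanishes at the centre. Lemma 12 then recovers the central value. Put
$$d_u(\mathfrak m)=\sum_{\mathfrak a\mathfrak b=\mathfrak m}\Big(\frac{N\mathfrak a}{N\mathfrak b}\Big)^u,\qquad\lambda_Y(\mathfrak m)=\frac1{2\pi i}\int_{(0)}d_u(\mathfrak m)\,Y^uu^2e^{u^2}du\in\mathbb R.$$

**Lemma 11.** *For each $Y>0$ there is a test function $h_Y$, with $\omega_0$ and $\mathfrak n_0$ trivial, that has coefficients $\lambda_Y$ and satisfies $\mathcal S(h_Y)\ll(Y+Y^{-1})^{3/4}$.*

*Proof.* For a Schwartz function $\Psi$ on $\mathbb A^2$ and $\operatorname{Re}u>1/2$, put
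$$f_u(g)=|\det g|^{1/2+u}\int_{\mathbb A^\times}\Psi((0,t)g)\,|t|^{1+2u}d^\times t,\qquad E_u(g)=\sum_{\gamma\in B(F)\backslash G(F)}f_u(\gamma g).$$
Let $\tilde\Psi$ be the Fourier transform of $\Psi$ in the second variable. The Whittaker function of $E_u$ at $a(y)$ is
$$|y|^{1/2+u}\int\tilde\Psi(ty,1/t)\,|t|^{2u}d^\times t.$$
Take $\Psi_v=1_{\mathcal O_v^2}$ at finite places. At $v\mid\infty$, take the Schwartz function determined by
$$\tilde\Psi_v(r,r')=\kappa_v(rr')\,|rr'|_v^{-1/2}\exp\big(-N_0\log^2|r/r'|_v\big).$$
The local integrals are then finite geometric sums and Gaussian integrals. They give
$$W_{E_u}(y)=c_0c_1^ue^{c_2u^2}\,\kappa(y_\infty)\,d_u(\mathfrak m_y)\,N\mathfrak m_y^{-1/2},$$
with constants $c_0,c_1>0$ and $0<c_2\le1/8$ that depend only on $F$. Therefore
$$h_Y=\frac1{2\pi ic_0}\int_{(3/4)}E_u\,(Y/c_1)^u\,u^2e^{(1-c_2)u^2}du$$
has coefficients $\lambda_Y$.

To bound $h_Y(g)$, reduction theory lets us assume that $g=n(b)a(y)k$, with $|y|\gg1$ and $k$ in the standard maximal compact subgroup. By Lemma 9(a), $\sum_{\gamma\ne1}H(\gamma g)^{5/4}\ll1$. So the terms with $\gamma\ne1$ contribute $O(Y^{3/4})$.

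The remaining term is $|y|^{1/2+u}f_u(k)$, and $f_u(k)$ is a Tate integral. It has at most simple poles at $u=0$ and $u=-1/2$. Away from these it is bounded in vertical strips, uniformly in $k$. Move the contour to $\operatorname{Re}u=-3/4$. The factor $u^2$ cancels the pole at $0$, so this term contributes $O(Y^{-1/2}+Y^{-3/4})$.

Differentiating $h_Y$ only changes $\Psi$ and introduces polynomials in $u$. So the derivatives obey the same bound. ∎

**Lemma 12.** *Let $\Lambda$ be entire, with at most exponential growth in vertical strips. Suppose that a nonzero constant multiple of $\Lambda$ is real on $i\mathbb R$. Then there is $x\le0$ such that*
$$|\Lambda(0)|^2\ll_\varepsilon e^{-3\varepsilon x}\Big|\int_{(2)}\int_{(0)}\Lambda(s+u)\Lambda(s-u)\,u^2e^{2s^2+2u^2+2xs}\,du\,ds\Big|.$$

*Proof.* We may assume $\Lambda\not\equiv0$. Put $J(x)=\int_{\mathbb R}\Lambda(it)e^{-t^2+ixt}dt$. Then $|J|$ is even, and shifting the contour shows that $J$ decays faster than any exponential. So $|J(x)|^2\cosh(\varepsilon x)$ attains a positive maximum at some $x\le0$.

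At that point its logarithm has nonpositive second derivative:
$$2\operatorname{Re}\frac{JJ''-J'^2}{J^2}+\frac{\varepsilon^2}{\cosh^2(\varepsilon x)}\le0.$$
Since $2\pi\Lambda(0)=\int J$, it follows that
$$|\Lambda(0)|^2\ll_\varepsilon|J(x)|^2\cosh(\varepsilon x)\ll_\varepsilon\cosh^3(\varepsilon x)\,\big|J(x)J''(x)-J'(x)^2\big|.$$
Finally,
$$JJ''-J'^2=-\frac12\iint\Lambda(it_1)\Lambda(it_2)(t_1-t_2)^2e^{-t_1^2-t_2^2+ix(t_1+t_2)}dt_1dt_2.$$
Put $it_1=s+u$ and $it_2=s-u$, and move the $s$-contour to $\operatorname{Re}s=2$. ∎

Let $\pi\in\mathcal F$, and let $N_\pi$ be the conductor in its functional equation. Define
$$\gamma(s)=N_\pi^{s/2}\,\frac{L_\infty(1/2+s,\pi)}{L_\infty(1/2,\pi)}\prod_p\Big(1-\frac sp\Big)\Big(1+\frac s{\bar p}\Big).$$
Here $p$ runs, with multiplicity, over the poles of $L_\infty(1/2+s,\pi)$ with $\operatorname{Re}p\ge-2$. There are $O(1)$ of them, and $|p|\ge1/2-\theta$. In the strip $-1\le\operatorname{Re}s\le3$, the function $\gamma$ is holomorphic, and Stirling's formula gives $\gamma(s)\ll C(\pi)^{\operatorname{Re}s/2}e^{O(|s|)}$.

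The polynomial factor in $\gamma$ is real on $i\mathbb R$. So, by the functional equation, Lemma 12 applies to $\Lambda(s)=\gamma(s)L(1/2+s,\pi)$. Let $x\le0$ be the point it provides, and put
$$k_\pi(s,Y)=\frac{e^{(2s-3\varepsilon)x}}{2\pi i}\int_{(0)}\gamma(s+u)\gamma(s-u)\,e^{u^2}Y^{-u}du.$$
This is holomorphic for $2\varepsilon\le\operatorname{Re}s\le2$. Moving the contour to $\operatorname{Re}u=\pm1$ shows that, in this strip,
$$k_\pi(s,Y)\ll C^{\operatorname{Re}s}e^{O(|s|)}(Y+Y^{-1})^{-1}.$$

The Hecke relations give
$$L(\tfrac12+s+u,\pi)L(\tfrac12+s-u,\pi)=L^S(1+2s,\omega)\sum_{\mathfrak m}\frac{\lambda_\pi(\mathfrak m)d_u(\mathfrak m)}{N\mathfrak m^{1/2+s}}.$$
Hence Lemma 12 and Mellin inversion yield
$$|L(\tfrac12,\pi)|^2\ll\int_0^\infty\Big|\int_{(2)}k_\pi(s,Y)\,e^{2s^2}L^S(1+2s,\omega)\sum_{\mathfrak m}\frac{\lambda_\pi(\mathfrak m)\lambda_Y(\mathfrak m)}{N\mathfrak m^{1/2+s}}\,ds\Big|\frac{dY}Y.$$
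For each $Y$, argue as in (10), with $h=h_Y$ and the line $\operatorname{Re}s=2\varepsilon$. This gives
$$\Big(\sum_{\pi\in\mathcal F}|L(\tfrac12,\pi)|^4\Big)^{1/2}\ll C^{3\varepsilon}\Big(\frac CQ\Big)^{1/2}\int_0^\infty(Y+Y^{-1})^{-1/4}\frac{dY}Y.$$
The integral converges, and Theorem 1(a) follows. ∎

### 6.3. Proof of Corollary 2

Include in $T$ each finite $v$ with $n_v\ge3$, taking $Q_v=N\mathfrak p_v^{\lfloor n_v/3\rfloor}$ and $\tau_v=\tau_v(\pi)$.

Let $v\mid\infty$, and suppose $C_v(\pi)$ exceeds a large constant depending on $A$. The hypothesis then gives $|\mu_1|\asymp|\mu_2|$, so $|\tau_v(\pi)|_v\asymp C_v(\pi)$. Include $v$ in $T$, with $\tau_v=\tau_v(\pi)$ and $Q_v=|\tau_v|_v^{1/3}$. At the other archimedean places take $C_v=C_v(\pi)$.

Now apply Theorem 1, with a larger $A$, and keep only the term $\pi$. If $L(s,\pi\times\sigma)$ has a pole, then $\pi\cong\tilde\sigma\otimes|\det|^{it}$. In that case the hypothesis forces $t\ll1$, and the bound is trivial. ∎

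## 7. Proof of Theorem 3

We may assume that the central value is nonzero. By [HK], the three representations then transfer to a quaternion algebra on which the trilinear period is nonzero. This algebra is split at all finite places, because $\sigma_1$ is unramified there. It is therefore determined by the archimedean components.

Let $T=\{v\mid\mathfrak q\}$ and $Q_v=q^m$ with $m=\operatorname{ord}_v\mathfrak q$. Thus $Q=N\mathfrak q$. Let $S$ consist of $T$ and the archimedean places. For factorizable vectors that are unit spherical vectors outside $S$, Ichino's formula [Ic] reads
$$\Big|\int\varphi\,\overline{\phi_1\phi_2}\Big|^2=c\,\frac{\zeta_F^S(2)^2\,L^S(\frac12,\pi\times\sigma_1\times\sigma_2)}{L^S(1,\mathrm{Ad}\,\pi)L^S(1,\mathrm{Ad}\,\sigma_1)L^S(1,\mathrm{Ad}\,\sigma_2)}\prod_{v\in S}I_v.\tag{11}$$
Here $c>0$ depends only on the measures, and $I_v$ is the integral of the product of the three local matrix coefficients.

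At infinity, fix unit vectors with $I_v\ne0$, depending only on the archimedean components. Let $h_1,h_2$ be the resulting unit vectors in the transfers of $\sigma_1,\sigma_2$ that are spherical at all finite places. Let $\varphi$ be the unit vector whose Kirillov function at each $v\in T$ is proportional to $1_{U_m}$. Put
$$\phi_1=\mathcal T_\alpha h_1,\qquad\phi_2=w\,\mathcal T_\alpha h_2,\qquad w=\prod_{v\in T}\begin{pmatrix}0&\tau_v(\pi)\\1&0\end{pmatrix}.$$

Since $T$ has no archimedean places, the proof of Lemma 8 uses only that $h_i$ is bounded and $K_v$-invariant, and that the quotient has finite volume. So it applies here. By Hölder's inequality, the left side of (11) is at most $\|\phi_1\|_4^2\|\phi_2\|_4^2\ll Q^\varepsilon$. The Euler factors of the triple product at $T$ equal $1$, by Lemma 6, and $L^S(1,\mathrm{Ad}\,\pi)\ll Q^\varepsilon$. It therefore remains to show that $I_v\gg Q_v^{-2}$ for $v\in T$.

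The representation $\pi_v$ is tempered. Indeed, in odd residue characteristic, a complementary series of $\mathrm{PGL}_2$ has conductor exponent at most $2$. Write $\sigma_{i,v}=|\cdot|^{u_i}\boxplus|\cdot|^{-u_i}$, and suppose first that the $u_i$ are imaginary. By [MV, Lemma 3.4.2], for unit vectors,
$$I_v=c_v\Big|\int_{F_v}\int_{F_v^\times}\big(W\,\overline{W_1f_2}\big)\big(a(y)\bar n(x)\big)\,|y|_v^{-1}d^\times y\,dx\Big|^2.$$
Here $W,W_1$ lie in the Whittaker models, $f_2$ lies in the induced model, and $c_v\asymp1$ depends only on $q$.

In our case, $W$ and $W_1$ both have Kirillov function proportional to $1_{U_m}$. Under $\bar n(x)$ with $x\in\mathfrak p^{2m}$, the first is multiplied by $\psi_v(\tau_v(\pi)x)$ and the second is fixed.

On the big Bruhat cell, the spherical section is proportional to $\max(1,|x|_v)^{-1-2u_i}$. The operator $\mathcal T_\alpha$ sends this function to
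$$Q_v^{-1/2}(1-q^{-1-2u_i})\,\psi_v(x)\,1_{\mathfrak p^{-m}}(x).$$
Since $\bar n(x)w=w\,n(\tau_v(\pi)x)$, the function $f_2(\bar n(x))$ is proportional to $\psi_v(\tau_v(\pi)x)1_{\mathfrak p^{2m}}(x)$.

So for unit vectors the double integral has absolute value $\operatorname{vol}(\mathfrak p^{2m})^{1/2}=Q_v^{-1}$. Restoring the norms of $\phi_1$ and $\phi_2$ gives
$$I_v=c_v'\,Q_v^{-2}\prod_{i=1}^2(1-q^{-1-2u_i})(1-q^{-1+2u_i}),\tag{12}$$
where $c_v'\asymp1$ depends only on $q$.

The matrix coefficients of $\phi_{i,v}$ are fixed finite combinations of translates of the spherical function of $\sigma_{i,v}$. Hence $I_v$ converges absolutely and is holomorphic in $(u_1,u_2)$ for $|\operatorname{Re}u_i|<1/4$, and (12) holds throughout that region. Since $|\operatorname{Re}u_i|\le7/64$, we obtain $I_v\gg Q_v^{-2}$. ∎
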